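# A logarithmic Weyl estimate for the CR Paneitz operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how fast the negative eigenvalues of the CR Paneitz operator accumulate at zero. On every closed strictly pseudoconvex CR three-manifold, the number of eigenvalues below $-\varepsilon$ is asymptotically bounded above and below by absolute multiples of $\Gamma\log^2\varepsilon$. Here $\Gamma\in[0,\infty]$ is an explicit CR invariant, which vanishes exactly in the embeddable case. The small eigenvalues of the Kohn Laplacian obey the same law. We also bound $\Gamma$ by a Monge–Ampère capacity. Hence the $j$-th negative eigenvalue on any non-embeddable manifold has size at least $e^{-C\sqrt j}$, and this is the true rate whenever the manifold is locally embeddable. On the Rossi sphere we obtain exact asymptotics.

## 1. Introduction

The CR Paneitz operator $P$ ties the analysis of a three-dimensional CR manifold to its embeddability. It is non-negative on embeddable manifolds [Tak20]. Conversely, its non-negativity implies embeddability when the Tanaka–Webster scalar curvature is positive [CCY12]. Its sign also enters the CR positive mass theorem [CMY17].

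Throughout, $(M,T^{1,0}M,\theta)$ is a closed strictly pseudoconvex pseudo-Hermitian three-manifold. Takeuchi [Tak24] proved that the spectrum of $P$ is discrete away from zero, and found infinitely many negative eigenvalues on the Rossi sphere. He asked whether every non-embeddable manifold has this property, and noted that the distribution of these eigenvalues was unknown even in his example. Later, Ho and Takeuchi [HT26] found infinitely many negative eigenvalues on certain tori, and Takeuchi [Tak26] showed that $P$ is always bounded below.

The same question of distribution arises for the Kohn Laplacian $\Box_b$. The manifold $M$ is non-embeddable if and only if positive eigenvalues of $\Box_b$ accumulate at zero [BdM75, Bur79, Koh86]. These *small eigenvalues* decrease faster than any power of their index [BE90]; see [ABRZ19] for the Rossi sphere. To our knowledge, no general lower bound for them was known.

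For $0<\varepsilon<1$, let $N_P(\varepsilon)$ be the number of eigenvalues of $P$ in $(-\infty,-\varepsilon]$, and $N_\Box(\varepsilon)$ the number of eigenvalues of $\Box_b$ in $[\varepsilon,1)$, both with multiplicity. For $0\ne f\in C^\infty(M,\mathbb C)$, set
$$
\mathcal E(f)=\int_M\bigl(Pf\cdot\bar f+|\bar\partial_bf|^4\bigr)\,\theta\wedge d\theta,
\qquad
\rho(f)=\operatorname{arsinh}\bigl(\tfrac12\max|f|\bigr).
$$
Neither quantity depends on $\theta$. Thus
$$
\Gamma(M)=\sup_{f\neq0}\frac{-\mathcal E(f)}{\rho(f)^2}\in[0,\infty]
$$
is a CR invariant. Our main result is a Weyl law up to absolute constants.

**Theorem 1.1.** *One has*
$$
\frac{\Gamma(M)}{192\pi^2}\le\liminf_{\varepsilon\to0}\frac{N_P(\varepsilon)}{\log^2\varepsilon}\le\limsup_{\varepsilon\to0}\frac{N_P(\varepsilon)}{\log^2\varepsilon}\le24\,\Gamma(M).
$$
*Both limits are unchanged if $N_P$ is replaced by $2N_\Box$. Moreover, $\Gamma(M)=0$ if and only if $M$ is embeddable.*

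This gives a gap in the closed range criterion. That criterion asks that $N_\Box$ be bounded, but it suffices that $N_\Box(\varepsilon)=o(\log^2\varepsilon)$ along a single sequence $\varepsilon\to0$.

We next compare $\Gamma(M)$ with the size of the hole that remains when one tries to fill $M$. A *collar* of $M$ is a pair $(W,\varphi)$ with the following properties:

- $W$ is a compact complex surface with smooth boundary $M\sqcup M'$, inducing the given CR structure on $M$.
- $\varphi\colon W\to[0,1]$ is smooth and strictly plurisubharmonic, with $\varphi^{-1}(1)=M$, $\varphi^{-1}(0)=M'$, and $d\varphi\ne0$ on $\partial W$.

With $d^c=\frac i2(\bar\partial-\partial)$, define
$$
\operatorname{Cap}(M)=\inf_{(W,\varphi)}\int_Md^c\varphi\wedge dd^c\varphi\in[0,\infty].
$$

**Theorem 1.2.** *One has $\Gamma(M)\le4\operatorname{Cap}(M)$. In particular, $M$ is embeddable if $\operatorname{Cap}(M)=0$.*

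A regular level set of the exhaustion of a hyperconcave end has capacity zero. So the last assertion extends the embeddability that follows from the work of Marinescu and Dinh [MD06].

If $M$ is locally embeddable, then it is the pseudoconvex boundary of a one-sided complex neighborhood [Dwi85], and hence $\operatorname{Cap}(M)<\infty$. This covers all real-analytic structures and all finite covers of embeddable ones. The two theorems therefore give the sharp decay rate.

**Corollary 1.3.** *Let $M$ be non-embeddable. Then $P$ has infinitely many negative eigenvalues $\mu_1\le\mu_2\le\cdots$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $\Box_b$ in $(0,1)$. There is $C>0$ such that*
$$
|\mu_j|\ge e^{-C\sqrt j},\qquad\lambda_j\ge e^{-C\sqrt j}\qquad(j\ge1).
$$
*If $M$ is locally embeddable, there is also $c>0$ such that $|\mu_j|,\lambda_j\le e^{-c\sqrt j}$ for all large $j$.*

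On the Rossi sphere $S^3_t$, $0<|t|<1$, the limit exists.

**Theorem 1.4.** *On $S^3_t$ one has*
$$
\lim_{\varepsilon\to0}\frac{N_P(\varepsilon)}{\log^2\varepsilon}=\frac1{2\log^2|t|}.
$$

The main point is the lower bound in Theorem 1.1, where a single function with $\mathcal E(f)<0$ must produce eigenvalues at every small scale. We conjugate $\bar\partial_b$ by the $k$-th symmetric power of $\left(\begin{smallmatrix}1&f\\0&1\end{smallmatrix}\right)$. This changes singular values by a factor of at most $e^{2k\rho(f)}$. It also produces a spectral flow of Dirac operators, whose leading term is a Chern–Simons integral proportional to $k^3\mathcal E(f)$. We show that, to leading order, negative flow can come only from small eigenvalues of $\Box_b$. The flow is computed by the method of Taubes [Tau07]. This argument uses no filling of $M$.

Section 2 fixes notation. Section 3 compares $N_P$ with $N_\Box$ by means of the Heisenberg calculus, and Section 4 computes the spectral flow. Sections 5, 6 and 7 prove Theorems 1.1, 1.2 and 1.4. Section 8 lists what remains open.

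## 2. CR manifolds

Let $T$ be the Reeb vector field, and let $Z_1$ be a local frame of $T^{1,0}M$ whose admissible coframe satisfies $d\theta=i\theta^1\wedge\theta^{\bar1}$. Subscripts $1,\bar1,0$ denote Tanaka–Webster covariant derivatives. We write $A_{11}$ for the torsion and $R$ for the scalar curvature. Integrals of functions, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $\theta\wedge d\theta$, which also orients $M$.

We identify a $(0,1)$-form $\beta\theta^{\bar1}$ with $\beta$. Then $\bar\partial_bu=u_{\bar1}$, $\bar\partial_b^*\beta=-\beta_{,1}$ and $\Box_b=\bar\partial_b^*\bar\partial_b$. The commutation relations [Lee88] read
$$
u_{1\bar1}-u_{\bar11}=iu_0,\qquad
u_{0\bar1}-u_{\bar10}=A_{\bar1\bar1}u_1,\qquad
\beta_{,1\bar1}-\beta_{,\bar11}=i\beta_{,0}-R\beta.
\tag{2.1}
$$

The CR Paneitz operator is real and formally self-adjoint. It is given by $Pu=(P_1u)_{,\bar1}=(P_{\bar1}u)_{,1}$, where
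$$
P_1u=u_{\bar111}+iA_{11}u_{\bar1},\qquad P_{\bar1}u=u_{1\bar1\bar1}-iA_{\bar1\bar1}u_1.
$$
If $\beta=\bar\partial_bu$, then (2.1) gives $P_{\bar1}u=\beta_{,1\bar1}+i\beta_{,0}$. Integration by parts yields
$$
\langle Pu,u\rangle=\|\beta_{,1}\|^2-\langle i\beta_{,0},\beta\rangle
=2\|\beta_{,1}\|^2-\|\beta_{,\bar1}\|^2-\langle R\beta,\beta\rangle,
\tag{2.2}
$$
$$
\langle Pu,\bar v\rangle=\int_M\bigl(\Box_bu\,\Box_bv-iA_{11}u_{\bar1}v_{\bar1}\bigr).
\tag{2.3}
$$
These identities hold whenever $u,v\in L^2$ and $\bar\partial_bu,\bar\partial_bv$ are smooth. The second form of (2.2) is the integrated Bochner formula of [CCY12].

## 3. Heisenberg calculus and small eigenvalues

Let $\Psi_H^m$ denote the Heisenberg pseudodifferential operators of order $m$, and $\|\cdot\|_m$ the norm of the Folland–Stein space $W_H^m$. An element of $\Psi_H^m$ maps $W_H^{l+m}$ to $W_H^l$, and it is compact on $L^2$ if $m<0$. We write $\sim$ for equality modulo smoothing operators. We use two known results.

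**Theorem 3.1** ([BG88, §25]; see [Tak24, §4]). *There are $S\in\Psi_H^0$ and $G\in\Psi_H^{-2}$ such that*
$$
\Box_bG+S\sim G\Box_b+S\sim I,\qquad S\sim S^*,\qquad\bar\partial_bS\sim0.
$$

**Theorem 3.2** ([Tak24, Theorems 1.1, 1.2 and §4]). *The maximal extension of $P$ is self-adjoint. Away from zero its spectrum consists of isolated eigenvalues of finite multiplicity, with smooth eigenfunctions. For $\lambda>0$, its spectral projection $E_\lambda$ for $[-\lambda,\lambda]$ satisfies $E_\lambda-S-\bar S\in\Psi_H^{-1}$.*

We also need that $P$ is bounded below [Tak26]. Here is a short proof. If $Pw=\mu w$ with $\mu\neq0$ and $w\ne0$, then $\bar\partial_bw\ne0$ and
$$
\mu\|\bar\partial_bw\|^2=\langle Pw,\Box_bw\rangle
=\|(\Box_bw)_1\|^2-\langle iA_{11}w_{\bar1},(\Box_bw)_1\rangle
\ge-\tfrac14\max|A_{11}|^2\,\|\bar\partial_bw\|^2.
$$

On $\mathbb S=\mathbb C\oplus(T^{0,1}M)^*$, consider
$$
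B(u,\beta)=(\bar\partial_b^*\beta,\bar\partial_bu).
$$
This is a symmetric first-order operator on a closed manifold, so it is essentially self-adjoint. For $0<\varepsilon\le1$, let $\chi_\varepsilon$ be the spectral projection of $B^2$ for $[0,\varepsilon)$. It preserves both summands of $\mathbb S$. Let $\mathcal H_\varepsilon$ be its range on functions, $\Pi$ the orthogonal projection onto $\mathcal H_1$, and $\mathcal V_\varepsilon=\mathcal H_1\ominus\mathcal H_\varepsilon$.

**Lemma 3.3.** *Let $m\ge0$ and $\delta>0$. The constants $C$ below are independent of $\varepsilon$.*

1. *$B\chi_1$ and $\Pi-S$ map $L^2$ continuously into $C^\infty$, and $\chi_\varepsilon$ preserves $C^\infty$.*
2. *$\|(1-\chi_\varepsilon)\psi\|_1\le C_\varepsilon\|B(1-\chi_\varepsilon)\psi\|$ for smooth $\psi$.*
3. *$\|B\chi_\varepsilon\psi\|_m\le C\varepsilon^{1/2-\delta}\|\psi\|$.*
4. *$\max|u|\le C\varepsilon^{-\delta}\|u\|$ for $u\in\mathcal V_\varepsilon$, and $N_\Box(\varepsilon)=\dim\mathcal V_\varepsilon\le C\varepsilon^{-2\delta}$.*

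*Proof.* The operator $\mathcal G(u,\beta)=(G\bar\partial_b^*\beta,\bar\partial_bGu)$ has order $-1$. Put
$$
\mathcal S=I-\mathcal GB=\operatorname{diag}(I-G\Box_b,\ I-\bar\partial_bG\bar\partial_b^*).
$$
Theorem 3.1 gives $\mathcal SB\sim0$. The identity $B\chi_1=\mathcal G(B\chi_1)^2+(\mathcal SB)\chi_1$ shows by induction that $B\chi_1$ maps $L^2$ continuously into every $W_H^m$. Next,
$$
1-\chi_\varepsilon=\mathcal GB(1-\chi_\varepsilon)+(\mathcal SB)B^{-1}(1-\chi_\varepsilon).
$$
This proves (2). It also shows that $\chi_\varepsilon-\mathcal S$ maps $L^2$ continuously into $C^\infty$, which completes (1).

For (3), interpolate between $\|B\chi_\varepsilon\psi\|\le\varepsilon^{1/2}\|\psi\|$ and $\|B\chi_\varepsilon\psi\|_l\le C_l\|\psi\|$, with $l$ large.

If $u\in\mathcal V_\varepsilon$, then $u=B\chi_1B^{-1}u$, so $\|u\|_l\le C_l\varepsilon^{-1/2}\|u\|$ for all $l$. Interpolation and the Sobolev embedding give the first part of (4). An orthonormal family in $\mathcal V_\varepsilon$ therefore satisfies $\sum|u_j|^2\le C\varepsilon^{-2\delta}$ pointwise. Integration gives the second part. ∎

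Let $L$ be the operator on $(0,1)$-forms with
$$
\langle L\beta,\beta\rangle=\|\beta_{,1}\|^2+\|\beta_{,\bar1}\|^2+m_0\|\beta\|^2.
$$
It has compact resolvent. As $t\to0$, its heat kernel on the diagonal is uniformly asymptotic to that of the Heisenberg model [Pon08, §5.1], which equals
$$
\frac1{4\pi^2}\int_{\mathbb R}\sum_{n\ge0}e^{-t(2n+1)|\xi|}|\xi|\,d\xi=\frac1{16t^2}.
$$
We may therefore fix $m_0\ge4$ so large that
$$
e^{-tL}(x,x)\le\frac1{15t^2}\qquad(t>0,\ x\in M).
\tag{3.1}
$$

Under positive scalar curvature, (2.2) turns small eigenfunctions of $\Box_b$ into negative directions of $P$ [CCY12, HT26]. In general it does so with a bounded number of exceptions.

**Lemma 3.4.** *There is $n_0$ such that each $\mathcal V_\varepsilon$ has a subspace $\mathcal V'_\varepsilon$ of codimension at most $n_0$ with*
$$
\langle P(u+\bar v),u+\bar v\rangle\le-\tfrac12\langle L\bar\partial_bu,\bar\partial_bu\rangle-\tfrac12\langle L\bar\partial_bv,\bar\partial_bv\rangle\qquad(u,v\in\mathcal V'_\varepsilon).
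$$

*Proof.* On $\mathcal H_1$ we have $\|\Box_bu\|\le\|\bar\partial_bu\|$. By (2.2) and (2.3), the left side is at most
$$
-\langle(L-C)\bar\partial_bu,\bar\partial_bu\rangle-\langle(L-C)\bar\partial_bv,\bar\partial_bv\rangle,
$$
with $C$ independent of $\varepsilon$. Define $\mathcal V'_\varepsilon$ by requiring $\bar\partial_bu$ to be orthogonal to the eigenforms of $L$ with eigenvalue at most $2C$. ∎

**Proposition 3.5.** *For each $\delta>0$ and all sufficiently small $\varepsilon$,*
$$
2N_\Box(\varepsilon)-C\le N_P(\varepsilon)\le2N_\Box(\varepsilon^{1+\delta})+C.
$$

*Proof.* The right side in Lemma 3.4 is at most $-2\varepsilon(\|u\|^2+\|v\|^2)\le-\varepsilon\|u+\bar v\|^2$. In particular, the sum $\mathcal V'_\varepsilon+\overline{\mathcal V'_\varepsilon}$ is direct. The first inequality follows from the min-max principle.

Choose $\lambda\ge1$ with $P\ge-\lambda$. By Theorem 3.2 and Lemma 3.3(1), $E_\lambda(\Pi+\bar\Pi)$ is a compact perturbation of the identity on $\operatorname{Ran}E_\lambda$. So it has a bounded right inverse $J$ on a closed subspace of finite codimension.

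Put $\eta=\varepsilon^{1+\delta}$. After imposing $2N_\Box(\eta)$ further linear conditions on an element $w$ of this subspace, we have
$$
w=E_\lambda z,\qquad z=\Pi Jw+\bar\Pi Jw,\qquad \Pi Jw\in\mathcal H_\eta,\quad\bar\Pi Jw\in\overline{\mathcal H_\eta}.
$$
The operator $P$ is real and factors through $\bar\partial_b$. Hence (2.2), (2.3) and Lemma 3.3(3) give
$$
|\langle Pz,z\rangle|+\|Pz\|^2\le C\varepsilon^{1+\delta/2}\|w\|^2.
$$
Moreover, $|\langle Pz,z\rangle-\langle Pw,w\rangle|=|\langle P(1-E_\lambda)z,z\rangle|\le\|Pz\|^2$. Thus $\langle Pw,w\rangle>-\varepsilon\|w\|^2$ for $w\neq0$ and small $\varepsilon$. This proves the second inequality. ∎

## 4. Spectral flow of Dirac operators

For $\sigma>0$, the metric $g_\sigma=\theta^2+4\sigma^{-2}|\theta^1|^2$ has volume form $2\sigma^{-2}\theta\wedge d\theta$. The bundle $\mathbb S$ is a Clifford module for $g_\sigma$, with
$$
c(\theta)=\begin{pmatrix}-i&0\\0&i\end{pmatrix},\qquad
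c(\theta^{\bar1})=\begin{pmatrix}0&0\\\sigma&0\end{pmatrix},\qquad
c(\theta^1)=\begin{pmatrix}0&-\sigma\\0&0\end{pmatrix}.
$$
The Clifford product of an oriented orthonormal coframe is $-1$.

Consider all operators on $\mathbb S\otimes\mathbb C^{k+1}$ of the form
$$
\mathcal L=\operatorname{diag}(-i\nabla_T,i\nabla_T)+\sigma B+Q,
$$
where $\sigma>0$ and $Q$ is bounded and self-adjoint on $L^2$. They are bounded perturbations of Dirac operators. So they are self-adjoint on the ordinary Sobolev space $H^1$, and their spectra are discrete and unbounded in both directions.

This family is convex. We can therefore enumerate the eigenvalues as $\cdots\le\xi_j(\mathcal L)\le\xi_{j+1}(\mathcal L)\le\cdots$, $j\in\mathbb Z$, continuously in $\mathcal L$. Set
$$
\nu(\mathcal L)=\max\{j\mid\xi_j(\mathcal L)<0\}.
$$
Then $\nu(\mathcal L)-\nu(\mathcal L')$ is the spectral flow from $\mathcal L$ to $\mathcal L'$, and $\nu$ is constant along paths of invertible operators. If $Q$ is the sum of a bounded non-negative operator and a self-adjoint operator of rank at most $n$, then monotonicity and interlacing give
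$$
\nu(\mathcal L+Q)\le\nu(\mathcal L)+n.
\tag{4.1}
$$

Let $r_k$ denote the representation of $SL(2,\mathbb C)$, and of its Lie algebra, on $\operatorname{Sym}^k\mathbb C^2=\mathbb C^{k+1}$. For $X,Y\in\mathfrak{su}(2)$, we have $|r_k(X)|\le k|X|$ in operator norm, and
$$
\operatorname{tr}\bigl(r_k(X)r_k(Y)\bigr)=\tfrac16k(k+1)(k+2)\operatorname{tr}(XY).
\tag{4.2}
$$

Fix $\sigma$, a unitary Clifford connection on $\mathbb S$, and an $\mathfrak{su}(2)$-valued one-form $\alpha$. Put
$$
\operatorname{CS}(\alpha)=\int_M\operatorname{tr}\bigl(\alpha\wedge d\alpha+\tfrac23\alpha\wedge\alpha\wedge\alpha\bigr).
$$
For $0\le s\le1$, let $\mathcal D_s$ be the Dirac operator twisted by $d+s\,r_k(\alpha)$. Asymptotic spectral flow is treated in [Tau07] for line bundles and in [DL22] for bundles of fixed rank. Our rank grows with $k$, so we give the proof.

**Proposition 4.1.** *As $k\to\infty$,*
$$
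\nu(\mathcal D_0)-\nu(\mathcal D_1)=\frac{k^3}{48\pi^2}\operatorname{CS}(\alpha)+O(k^{14/5}).
$$
*For fixed $a>0$ and large $k$, the operator $\mathcal D_1$ has at most $a^3k^3\operatorname{Vol}(g_\sigma)$ eigenvalues in $[-ak^{2/3},ak^{2/3}]$.*

*Proof.* All pointwise norms are operator norms, and constants are independent of $k$ and $s$. The curvature $F$ of the twisting connection satisfies $|F|+|\nabla F|\le Ck$. Let $\mathcal K_t$ be the kernel of $e^{-t\mathcal D_s^2}$, and let $p_t$ be the scalar heat kernel. The Lichnerowicz formula and Kato's inequality [HSU80] give
$$
|\mathcal K_t(x,y)|\le e^{Ckt}p_t(x,y).
\tag{4.3}
$$
Take $t=a^{-2}k^{-4/3}$. The number of eigenvalues in the second assertion is at most
$$
e\operatorname{Tr}e^{-t\mathcal D_1^2}\le(2e+o(1))(k+1)(4\pi t)^{-3/2}\operatorname{Vol}(g_\sigma).
$$
This proves that assertion.

Let $\mathcal K^0_t$ be the untwisted kernel tensored with the identity, and put $c(F)=\sum_{j<l}c(e^j)c(e^l)F_{jl}$. We claim that, for $t\le1/k$,
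$$
\mathcal K_t(y,y)=\mathcal K^0_t(y,y)-(4\pi t)^{-3/2}t\,c(F_y)+O(k+k^2t^{1/2}).
\tag{4.4}
$$

Use normal coordinates and the radial gauge centered at $y$, and let $r=\operatorname{dist}(x,y)$. The connection form is $\omega_l(x)=\int_0^1\tau x^jF_{jl}(\tau x)\,d\tau$. Consequently,
$$
\omega(\partial_r)=0,\qquad|\omega|+|F_x-F_y|\le Ckr,\qquad|d^*\omega|\le C(kr+k^2r^2).
$$
The last bound uses the antisymmetry of $F$. In this gauge,
$$
\mathcal D_s^2=\mathcal D_0^2-2\omega^j\nabla_j+d^*\omega-\omega^j\omega_j+c(F).
$$

Let $\zeta$ be a cutoff function equal to $1$ near $y$, and put $\widetilde{\mathcal K}_t(x)=\zeta(x)\mathcal K^0_t(x,y)(I-t\,c(F_y))$. The derivative $\omega^j\nabla_j$ annihilates the Gaussian factor in the usual expansion of $\mathcal K_t^0$. Hence
$$
|(\partial_t+\mathcal D_s^2)\widetilde{\mathcal K}_t|\le C(kr+k^2r^2+k^2t)\,t^{-3/2}e^{-r^2/4t}+Ck^2t.
$$
Duhamel's formula, (4.3) and the Gaussian upper bound for $p_t$ now give
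$$
|\mathcal K_t(y,y)-\widetilde{\mathcal K}_t(y)|\le Ct\,(kt^{1/2}+k^2t)\,t^{-3/2}.
$$
This proves (4.4).

The function $\Phi(x)=\sqrt{t/\pi}\int_{-\infty}^xe^{-ty^2}dy$ differs from the indicator function of $[0,\infty)$ by at most $e^{-tx^2}$. Sum $\Phi(\xi_j(\mathcal D_1))-\Phi(\xi_j(\mathcal D_0))$ over $j$ and use (4.3). We obtain
$$
\nu(\mathcal D_0)-\nu(\mathcal D_1)=\sqrt{t/\pi}\int_0^1\operatorname{Tr}\bigl(c(r_k\alpha)e^{-t\mathcal D_s^2}\bigr)ds+O(kt^{-3/2}).
$$
The first term of (4.4) contributes nothing, because $r_k\alpha$ is traceless. Also,
$$
\operatorname{tr}\bigl(c(r_k\alpha)c(F)\bigr)\,d\mathrm{vol}=-2\operatorname{tr}(r_k\alpha\wedge F).
$$
The spectral flow is therefore
$$
\frac1{4\pi^2}\int_0^1\!\!\int_M\operatorname{tr}(r_k\alpha\wedge F)\,ds+O\bigl(k^3t^{1/2}+k^4t+kt^{-3/2}\bigr).
$$
Insert $F=r_k(s\,d\alpha+s^2\alpha\wedge\alpha)$, apply (4.2), and take $t=k^{-6/5}$. ∎

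## 5. Proof of Theorem 1.1

### 5.1. The functional $\mathcal E$ as a Chern–Simons integral

Given $f$, put $\beta=f_{\bar1}$ and
$$
g_f=\begin{pmatrix}1&f\\0&1\end{pmatrix},\qquad
b=g_f^{-1}Z_{\bar1}g_f=\begin{pmatrix}0&\beta\\0&0\end{pmatrix},\qquad
K=\begin{pmatrix}|\beta|^2&\beta_{,1}\\ \overline{\beta_{,1}}&-|\beta|^2\end{pmatrix}.
$$
The $SU(2)$-connections that extend $g_f^{-1}\bar\partial_b\,g_f$ are exactly those with connection form
$$
\alpha^a=b\,\theta^{\bar1}-b^*\theta^1+ia\,\theta,
$$
where $a$ takes values in the traceless Hermitian matrices.

**Lemma 5.1.** *The curvature of $\alpha^a$ satisfies $F(Z_1,Z_{\bar1})=K-a$, and*
$$
\operatorname{CS}(\alpha^a)=2\mathcal E(f)-\int_M\operatorname{tr}(K-a)^2.
$$

*Proof.* The structure equations give
$$
d\alpha^0=(b_{,1}+(b_{,1})^*)\,\theta^1\wedge\theta^{\bar1}
+\theta\wedge\bigl((b_{,0}-A_{\bar1\bar1}b^*)\theta^{\bar1}-((b_{,0})^*-A_{11}b)\theta^1\bigr).
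$$
Since $K=b_{,1}+(b_{,1})^*+[b,b^*]$, the curvature formula follows.

In $\operatorname{CS}(\alpha^0)$ the cubic term vanishes, and the torsion terms vanish because $b^2=0$. What remains is $\operatorname{CS}(\alpha^0)=-2\langle i\beta_{,0},\beta\rangle$. Adding $ia\theta$ changes the integral by $\int_M\operatorname{tr}(2aK-a^2)$. Finally, $\operatorname{tr}K^2=2|\beta_{,1}|^2+2|\beta|^4$, and the claim follows from (2.2). ∎

Write $\alpha_f=\alpha^K$. Its curvature vanishes on the contact distribution, and $\operatorname{CS}(\alpha_f)=2\mathcal E(f)$.

### 5.2. The lower bound

**Proposition 5.2.** *If $\tau>\rho(f)$, then*
$$
\liminf_{k\to\infty}\frac{N_\Box(e^{-4k\tau})}{k^2}\ge-\frac{\mathcal E(f)}{24\pi^2}.
$$

*Proof.* Put $\varepsilon=e^{-4k\tau}$. For $0\le s\le1$, twist covariant derivatives by $d+r_k(\alpha_{sf})$. For a section $\psi=(u,\beta)$ of $\mathbb S\otimes\mathbb C^{k+1}$, set
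$$
B_s\psi=(-\beta_{,1},u_{,\bar1}),\qquad
\mathcal T_s\psi=(-iu_{,0}+u,\ i\beta_{,0}+(1-R)\beta).
$$
Then $B_s=U_s^*BU_s$, where
$$
U_s=\operatorname{diag}\bigl(r_k(g_{sf}),\,(r_k(g_{sf})^*)^{-1}\bigr).
$$
We remove the spectrum of $B^2$ below $\varepsilon$ by defining
$$
\widetilde B_s=U_s^*B(1-\chi_\varepsilon)U_s,\qquad Q_s=B_s-\widetilde B_s,\qquad
\mathcal L_{s,\sigma}=\mathcal T_s+\sigma\widetilde B_s.
$$
The operators $\mathcal L_{s,\sigma}$ belong to the family of Section 4. Their eigensections are smooth by Lemma 3.3(1) and ellipticity.

We have $|g_{sf}^{\pm1}|\le e^{\rho(f)}$, so the derivatives of $U_s$ of order $m$ are $O(k^me^{k\rho(f)})$. By Lemma 3.3(3), with $\delta$ small and $k$ large,
$$
\|Q_s\|+\|\mathcal T_sQ_s\|\le Ck^3e^{2k\rho(f)}\varepsilon^{1/2-\delta}\le\tfrac14.
\tag{5.1}
$$

For smooth $\psi$, write
$$
X=\|\widetilde B_s\psi\|,\qquad Y^2=\|\psi\|^2+\|u_{,1}\|^2+\|\beta_{,\bar1}\|^2.
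$$
Since $F(Z_1,Z_{\bar1})=0$, the first and third identities in (2.1) survive the twisting. They give $\langle\mathcal T_s\psi,\psi\rangle=Y^2-\|B_s\psi\|^2$. The second identity acquires a curvature term of size $O(k)|u|$, and
$$
\operatorname{Re}\langle\mathcal T_s\psi,B_s\psi\rangle=\operatorname{Re}\langle-i(u_{,0\bar1}-u_{,\bar10}),\beta\rangle+O(\|\psi\|\,\|B_s\psi\|).
$$
Together with (5.1), these facts yield
$$
\langle\mathcal T_s\psi,\psi\rangle\ge\tfrac12Y^2-2X^2,
\tag{5.2}
$$
$$
|\operatorname{Re}\langle\mathcal T_s\psi,\widetilde B_s\psi\rangle|\le C(k\|\psi\|+X+Y)\|\psi\|,
\tag{5.3}
$$
with $C$ independent of $k$ and $s$.

Fix $\sigma_0\ge1$. Let $\mathcal D_0,\mathcal D_1$ be the Dirac operators of Proposition 4.1 for $g_{\sigma_0}$ and $\alpha=\alpha_f$. We estimate the flow between them along a path that passes through large values of $\sigma$.

*Step 1. For fixed $k$ and all sufficiently large $\sigma$, the operator $\mathcal L_{s,\sigma}$ is invertible for every $s\in[0,1]$.*

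Constants $C_k$ may depend on $k$, but not on $s$ or $\sigma$. Suppose $\mathcal L_{s,\sigma}\psi=0$. Write $\psi=\psi_0+\psi_1$, with $\psi_0=U_s^{-1}\chi_\varepsilon U_s\psi$. Then $\widetilde B_s\psi_0=0$, and $\|\psi_1\|_1\le C_kX$ by Lemma 3.3(2).

Pairing the equation with $\psi_0$ gives $\langle\mathcal T_s\psi,\psi_0\rangle=0$. The operator $\mathcal T_s$ has Heisenberg order two. So (5.1) and (5.2) imply
$$
\|\psi_0\|_1^2\le C_k\langle\mathcal T_s\psi_0,\psi_0\rangle=-C_k\langle\mathcal T_s\psi_1,\psi_0\rangle\le C_k\|\psi_1\|_1\|\psi_0\|_1.
$$
Hence $\|\psi\|_1\le C_kX$. Pairing the equation with $\widetilde B_s\psi$ and using (5.3), we get $\sigma X^2\le C_kX^2$. For large $\sigma$ this forces $X=0$, and then $\psi=0$.

Thus, for all sufficiently large $\sigma_1$,
$$
\nu(\mathcal L_{1,\sigma_1})=\nu(\mathcal L_{0,\sigma_1}).
\tag{5.4}
$$

*Step 2. The side $s=0$.*

Fix $\varepsilon_0$, independent of $k$, such that $\|B\chi_{\varepsilon_0}\|+\|\mathcal T_0B\chi_{\varepsilon_0}\|\le\frac14$. By the argument of Step 1, the operator $\mathcal L'_\sigma=\mathcal T_0+\sigma B(1-\chi_{\varepsilon_0})$ is invertible for all large $\sigma$. Both $\mathcal L'_\sigma$ and $\mathcal D_0$ are sums of $k+1$ copies of operators independent of $k$. Therefore
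$$
\nu(\mathcal L'_{\sigma_1})-\nu(\mathcal D_0)=(k+1)n_1,
$$
where $n_1$ is independent of $k$ and of large $\sigma_1$.

For large $k$ we have $\varepsilon<\varepsilon_0$. The difference $\mathcal L_{0,\sigma_1}-\mathcal L'_{\sigma_1}=\sigma_1B(\chi_{\varepsilon_0}-\chi_\varepsilon)$ has finite rank and at most $(k+1)N_\Box(\varepsilon)$ negative eigenvalues. By (4.1),
$$
\nu(\mathcal L_{0,\sigma_1})\le\nu(\mathcal D_0)+(k+1)(N_\Box(\varepsilon)+n_1).
\tag{5.5}
$$

*Step 3. The side $s=1$.*

Let $\xi(\sigma)=\xi_j(\mathcal L_{1,\sigma})$ for $\sigma\ge1$. By analytic perturbation theory, $\xi$ is continuous and piecewise analytic. Off a discrete set, $\xi'=\langle\widetilde B_1\psi,\psi\rangle$ for a unit eigensection $\psi$.

Suppose that $\xi<0\le\xi'$ at such a point. Then $\langle\mathcal T_1\psi,\psi\rangle=\xi-\sigma\xi'\le-|\xi|$, so (5.2) gives
$$
|\xi|+\tfrac12Y^2\le2X^2.
$$
Pair the eigenvalue equation with $\widetilde B_1\psi$. By (5.3),
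$$
\sigma X^2+|\xi|\xi'=-\operatorname{Re}\langle\mathcal T_1\psi,\widetilde B_1\psi\rangle\le C(k+3X).
$$
Absorbing the last term, we obtain
$$
|\xi|(\sigma+\xi')\le C_1k,
$$
with $C_1$ independent of $k$, $\sigma$ and $\sigma_0$.

Put $\Lambda=(C_1k)^{2/3}$. While $\xi\le-\Lambda$, it can increase only for $\sigma\le\Lambda^{1/2}$, and only at speed at most $\Lambda^{1/2}$. Hence $\xi(\sigma_0)<-2\Lambda$ implies $\xi(\sigma)<-\Lambda$ for all $\sigma\ge\sigma_0$. It follows that
$$
\nu(\mathcal L_{1,\sigma_0}+2\Lambda)\le\nu(\mathcal L_{1,\sigma_1}).
\tag{5.6}
$$

*Step 4. Conclusion.*

The difference $\mathcal D_1-\mathcal L_{1,\sigma_0}$ is the sum of $\sigma_0Q_1$ and a fixed endomorphism of $\mathbb S$. Its norm is less than $\Lambda$ for large $k$. So (4.1) and (5.4)–(5.6) give
$$
\nu(\mathcal D_1+3\Lambda)\le\nu(\mathcal D_0)+(k+1)(N_\Box(\varepsilon)+n_1).
$$
By the second part of Proposition 4.1,
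$$
\nu(\mathcal D_1)-\nu(\mathcal D_1+3\Lambda)\le27C_1^2k^3\operatorname{Vol}(g_{\sigma_0}).
$$
By its first part and Lemma 5.1,
$$
\nu(\mathcal D_1)-\nu(\mathcal D_0)=-\frac{k^3}{24\pi^2}\mathcal E(f)+o(k^3).
$$
Combining these, we find
$$
-\frac{\mathcal E(f)}{24\pi^2}\le\liminf_{k\to\infty}\frac{N_\Box(e^{-4k\tau})}{k^2}+27C_1^2\operatorname{Vol}(g_{\sigma_0}).
$$
The last term tends to zero as $\sigma_0\to\infty$. ∎

### 5.3. The upper bound

Conversely, many small eigenvalues produce one function with very negative $\mathcal E$. We use an inequality for orthonormal systems of the type introduced by Lieb [Lie83], and prove it by Rumin's argument [Rum11].

**Proposition 5.3.** *Let $\delta>0$. If $n=\dim\mathcal V'_\varepsilon\ge1$, then some $f\in\mathcal V'_\varepsilon$ satisfies*
$$
\mathcal E(f)\le-\frac n{48},\qquad\rho(f)\le\bigl(\tfrac12+2\delta\bigr)|\log\varepsilon|+C,
$$
*where $C$ is independent of $\varepsilon$.*

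*Proof.* Choose a basis $(u_j)$ of $\mathcal V'_\varepsilon$ such that the forms $\beta_j=\bar\partial_bu_j$ are orthonormal for $\langle L\cdot,\cdot\rangle$. Put $q=\sum|\beta_j|^2$.

Let $e_x(\lambda)$ be the value at $(x,x)$ of the kernel of $1_{[0,\lambda]}(L)$. Taking $t=2/\lambda$ in (3.1) gives $e_x(\lambda)\le e^2\lambda^2/60\le\lambda^2/8$. By Bessel's inequality,
$$
\sum_j|1_{[0,\lambda]}(L)\beta_j(x)|^2\le\int_{(0,\lambda]}y^{-1}\,de_x(y)\le\frac\lambda4.
$$
The triangle inequality in $\mathbb C^n$ then yields
$$
n=\int_0^\infty\sum_j\|1_{(\lambda,\infty)}(L)\beta_j\|^2\,d\lambda
\ge\int_M\int_0^\infty\bigl(\sqrt q-\tfrac12\sqrt\lambda\bigr)_+^2\,d\lambda=\frac23\int_Mq^2.
$$

The average of $|\sum z_j\beta_j|^4$ over $|z_1|=\dots=|z_n|=1$ is at most $2q^2$. So we can choose the $z_j$ with $\int_M|\sum z_j\beta_j|^4\le3n$. For $f=12^{-1/2}\sum z_ju_j$, Lemma 3.4 gives
$$
\mathcal E(f)\le-\frac n{24}+\frac{3n}{144}=-\frac n{48}.
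$$
Finally, $\|f\|^2\le\varepsilon^{-1}\|\bar\partial_bf\|^2\le n/\varepsilon$. Lemma 3.3(4) gives $\max|f|\le C\varepsilon^{-1/2-2\delta}$, which is the required bound for $\rho(f)$. ∎

*Proof of Theorem 1.1.* Apply Proposition 5.2 with $k=\lfloor|\log\varepsilon|/4\tau\rfloor$. Letting $\tau\downarrow\rho(f)$ and taking the supremum over $f$, we get
$$
\liminf_{\varepsilon\to0}\frac{N_\Box(\varepsilon)}{\log^2\varepsilon}\ge\frac{\Gamma(M)}{384\pi^2}.
$$
Proposition 5.3 gives
$$
N_\Box(\varepsilon)-n_0\le48\,\Gamma(M)\Bigl(\bigl(\tfrac12+2\delta\bigr)|\log\varepsilon|+C\Bigr)^2,
$$
so the corresponding upper limit is at most $12\,\Gamma(M)$. By Proposition 3.5, the two limits for $N_P$ are twice those for $N_\Box$.

If $M$ is embeddable, then $N_\Box$ is bounded, and the lower bound forces $\Gamma(M)=0$. If $M$ is not embeddable, then $N_\Box$ is unbounded. Hence $\mathcal V'_\varepsilon\ne0$ for small $\varepsilon$, and Proposition 5.3 gives $\Gamma(M)>0$. ∎

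## 6. Proof of Theorem 1.2

We use two Dirichlet problems on a compact Kähler manifold, each component of which has non-empty smooth boundary.

- The non-degenerate complex Monge–Ampère equation with smooth data has a smooth solution if it has a smooth strictly plurisubharmonic subsolution with the same boundary values. The solution dominates the subsolution [GL10, Theorem 1.1].
- On a holomorphic vector bundle, every smooth Hermitian metric over the boundary extends to a smooth metric whose curvature has zero contraction with the Kähler form [Don92, Theorem 1].

The idea of using the second problem to bound a Chern–Simons integral on the boundary is also due to Donaldson.

*Proof of Theorem 1.2.* Let $(W,\varphi)$ be a collar, and put $V=\int_Md^c\varphi\wedge dd^c\varphi$. Orient both $M$ and $M'$ by $d^c\varphi\wedge dd^c\varphi$. If a function $u$ is constant on $M$ or on $M'$, we write $du=\dot u\,d\varphi$ there.

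Fix $0<\eta<1$. Since $\varphi$ is a subsolution, there is a smooth strictly plurisubharmonic $v$ with
$$
(dd^cv)^2=\eta^2(dd^c\varphi)^2,\qquad v=\varphi\ \text{ on }\partial W.
$$
We have $\varphi\le v\le1$, so $0\le\dot v\le1$ on $M$. Set
$$
\omega=dd^c(v+\eta\varphi),\qquad h=\frac{v-\eta\varphi}{1-\eta}.
$$
Then $\omega$ is Kähler and $dd^ch\wedge\omega=0$. Thus $h$ is harmonic, with $h=1$ on $M$ and $h=0$ on $M'$. On $M'$ we have $0\le(1-\eta)\dot h\le\dot v$. Stokes' theorem gives
$$
(1-\eta)^2\int_{M'}\dot h^2\,d^c\varphi\wedge dd^c\varphi\le\int_{M'}d^cv\wedge dd^cv\le\int_Md^cv\wedge dd^cv\le V.
\tag{6.1}
$$

Given $f$, let $H$ be the metric on $W\times\mathbb C^2$ with
$$
F_H\wedge\omega=0,\qquad H=(g_fg_f^*)^{-1}\ \text{ on }M,\qquad H=I\ \text{ on }M'.
$$
The function $\log\det H$ is harmonic with zero boundary values, so $\det H=1$. For each constant unit vector $z$, the function $\log(z^*Hz)$ is subharmonic. The maximum principle therefore gives $H\le e^{2\rho(f)h}I$. On $M'$, the matrix $\dot H$ is thus traceless, Hermitian, and at most $2\rho(f)\dot h\,I$. Hence
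$$
\operatorname{tr}\dot H^2\le8\rho(f)^2\dot h^2\qquad\text{on }M'.
\tag{6.2}
$$

Write $H^{-1}=gg^*$, with $g$ upper triangular and with positive diagonal. Then $g=g_f$ on $M$ and $g=I$ on $M'$. The columns of $g$ form a unitary frame, in which the Chern connection has the form
$$
\alpha=g^{-1}\bar\partial g-(g^{-1}\bar\partial g)^*.
$$
Its pullback to $M$ is one of the forms $\alpha^a$ of Lemma 5.1. Its pullback to $M'$ is $i\dot H\,d^c\varphi$.

The curvature $F$ of $\alpha$ is anti-self-dual, so $\operatorname{tr}(F\wedge F)\ge0$. Lemma 5.1, Stokes' theorem, (6.1) and (6.2) now give
$$
2\mathcal E(f)\ge\operatorname{CS}(\alpha|_M)\ge\operatorname{CS}(\alpha|_{M'})
=-\int_{M'}\operatorname{tr}\dot H^2\,d^c\varphi\wedge dd^c\varphi\ge-\frac{8\rho(f)^2V}{(1-\eta)^2}.
$$
Letting $\eta\to0$ yields $\Gamma(M)\le4V$. The last assertion of the theorem follows from Theorem 1.1. ∎

*Proof of Corollary 1.3.* By Theorem 1.1, both counting functions are at least $c\log^2\varepsilon$ for small $\varepsilon$. If $M$ is locally embeddable, Theorems 1.1 and 1.2 show that they are also at most $C\log^2\varepsilon$. Inverting these inequalities gives the stated bounds. ∎

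## 7. Eigenvalue asymptotics on the Rossi sphere

On $S^3\subset\mathbb C^2$, let $Z_1=\bar w\partial_z-\bar z\partial_w$, and take the standard contact form. The Rossi sphere $S^3_t$ has $T^{0,1}$ spanned by $Z=Z_{\bar1}+tZ_1$. Its Kohn Laplacian is $(1-t^2)^{-1}Z^*Z$.

The spherical harmonics of degree $d$ split into $d+1$ orthogonal blocks; see [ABRZ19] and [Tak24, §5]. Each block has an orthonormal basis $e_0,\dots,e_d$ with
$$
Z_1e_q=c_{q+1}e_{q+1},\qquad Z_{\bar1}e_q=-c_qe_{q-1},\qquad c_q=\sqrt{q(d-q+1)}.
$$
Constants in this section may depend on $t$.

**Lemma 7.1.** *On a block of degree $d\ge2$, all singular values of $Z$ except the smallest are at least $c\sqrt d$. The smallest is $0$ if $d$ is even. If $d=2l-1$, it lies between $d^{-C}|t|^l$ and $d^C|t|^l$.*

*Proof.* Let $Z'\colon e_0^\perp\to e_d^\perp$ be the compression of $Z$. Then $Z'=(I-tJ)Z_{\bar1}$, where
$$
Je_{q-1}=\frac{c_{q+1}}{c_q}e_{q+1}\quad(1\le q\le d-2),\qquad Je_{d-2}=Je_{d-1}=0.
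$$
Since $c_{q+1}/c_q\le\sqrt{(q+1)/q}$, we have $\|J^n\|\le\sqrt{2n+1}$. So $(I-tJ)^{-1}$ is bounded uniformly in $d$. As $c_q\ge\sqrt d$ for $1\le q\le d$, we obtain
$$
\|Z'v\|\ge c\sqrt d\,\|v\|\qquad(v\perp e_0).
\tag{7.1}
$$
This proves the first assertion.

If $d$ is even, then $Z$ maps the span of the even-indexed vectors into the smaller span of the odd-indexed ones. Hence it has a kernel.

Let $d=2l-1$. Define $u=\sum_{j=0}^{l-1}x_je_{2j}$ by $x_0=1$ and $x_{j+1}=t\,x_jc_{2j+1}/c_{2j+2}$. Then $Zu=tc_dx_{l-1}e_d$. The product of the ratios $c_q/c_{q+1}$ over any subset of $\{1,\dots,d-1\}$ lies in $[d^{-1/2},d^{1/2}]$. Therefore
$$
1\le\|u\|\le C\sqrt d,\qquad|t|^l\le\|Zu\|\le d\,|t|^l.
$$
This gives the upper bound.

For the lower bound, write an arbitrary vector as $y=au+v$ with $v\perp e_0$. The projection of $Zy$ to $e_d^\perp$ is $Z'v$, so $\|v\|\le C\|Zy\|$ by (7.1). Then
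$$
|a|\,\|Zu\|\le\|Zy\|+\|Zv\|\le Cd\,\|Zy\|.
$$
Hence $\|y\|\le Cd^{3/2}|t|^{-l}\|Zy\|$. ∎

*Proof of Theorem 1.4.* By Lemma 7.1, with finitely many exceptions the eigenvalues of $\Box_b$ in $(0,1)$ are numbers $|t|^{2l}l^{O(1)}$, one for each $l$, with multiplicity $2l$. Thus
$$
N_\Box(\varepsilon)=(1+o(1))\Bigl(\frac{\log\varepsilon}{2\log|t|}\Bigr)^2.
$$
Proposition 3.5 completes the proof. ∎

## 8. Concluding remarks

By Theorem 1.1, the upper and lower limits of $N_P(\varepsilon)/\log^2\varepsilon$ differ by at most an absolute factor. We have not proved that they agree in general, although they do on the Rossi sphere.

**Problem 8.1.** Does $N_P(\varepsilon)/\log^2\varepsilon$ always converge in $[0,\infty]$?

Theorem 1.2 shows that a large negative spectrum prevents $M$ from being filled far inward. A converse would construct complex collars from spectral data.

**Problem 8.2.** Is there an absolute constant $C$ such that $\operatorname{Cap}(M)\le C\,\Gamma(M)$ for every locally embeddable $M$?

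## References

[ABRZ19] T. Abbas, M. M. Brown, A. Ramasami, and Y. E. Zeytuncu, *Spectrum of the Kohn Laplacian on the Rossi sphere*, Involve **12** (2019), 125–140.

[BdM75] L. Boutet de Monvel, *Intégration des équations de Cauchy-Riemann induites formelles*, Séminaire Goulaouic-Lions-Schwartz 1974–1975, Exp. No. 9.

[BE90] D. M. Burns and C. L. Epstein, *Embeddability for three-dimensional CR-manifolds*, J. Amer. Math. Soc. **3** (1990), 809–841.

[BG88] R. Beals and P. Greiner, *Calculus on Heisenberg manifolds*, Ann. of Math. Stud. 119, Princeton University Press, 1988.

[Bur79] D. M. Burns, *Global behavior of some tangential Cauchy-Riemann equations*, Partial differential equations and geometry (Park City, 1977), Dekker, 1979, 51–56.

[CCY12] S. Chanillo, H.-L. Chiu, and P. Yang, *Embeddability for 3-dimensional Cauchy-Riemann manifolds and CR Yamabe invariants*, Duke Math. J. **161** (2012), 2909–2921.

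[CMY17] J.-H. Cheng, A. Malchiodi, and P. Yang, *A positive mass theorem in three dimensional Cauchy-Riemann geometry*, Adv. Math. **308** (2017), 276–347.

[DL22] X. Dai and Y. Li, *Asymptotic spectral flow*, arXiv:2207.04811.

[Don92] S. K. Donaldson, *Boundary value problems for Yang-Mills fields*, J. Geom. Phys. **8** (1992), 89–122.

[Dwi85] R. Dwilewicz, *Embeddability of smooth Cauchy-Riemann manifolds*, Ann. Mat. Pura Appl. **139** (1985), 15–43.

[GL10] B. Guan and Q. Li, *Complex Monge-Ampère equations and totally real submanifolds*, Adv. Math. **225** (2010), 1185–1223.

[HSU80] H. Hess, R. Schrader, and D. A. Uhlenbrock, *Kato's inequality and the spectral distribution of Laplacians on compact Riemannian manifolds*, J. Differential Geom. **15** (1980), 27–37.

[HT26] P. T. Ho and Y. Takeuchi, *Non-embeddable torus and CR Paneitz operator*, arXiv:2606.24508.

[Koh86] J. J. Kohn, *The range of the tangential Cauchy-Riemann operator*, Duke Math. J. **53** (1986), 525–545.

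[Lee88] J. M. Lee, *Pseudo-Einstein structures on CR manifolds*, Amer. J. Math. **110** (1988), 157–178.

[Lie83] E. H. Lieb, *An $L^p$ bound for the Riesz and Bessel potentials of orthonormal functions*, J. Funct. Anal. **51** (1983), 159–165.

[MD06] G. Marinescu and T.-C. Dinh, *On the compactification of hyperconcave ends and the theorems of Siu-Yau and Nadel*, Invent. Math. **164** (2006), 233–248.

[Pon08] R. S. Ponge, *Heisenberg calculus and spectral theory of hypoelliptic operators on Heisenberg manifolds*, Mem. Amer. Math. Soc. **194** (2008), no. 906.

[Rum11] M. Rumin, *Balanced distribution-energy inequalities and related entropy bounds*, Duke Math. J. **160** (2011), 567–597.

[Tak20] Y. Takeuchi, *Nonnegativity of the CR Paneitz operator for embeddable CR manifolds*, Duke Math. J. **169** (2020), 3417–3438.

[Tak24] Y. Takeuchi, *CR Paneitz operator on non-embeddable CR manifolds*, arXiv preprint, July 2024.

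[Tak26] Y. Takeuchi, *Lower bounds for the critical CR GJMS operator*, arXiv:2609.26371.

[Tau07] C. H. Taubes, *Asymptotic spectral flow for Dirac operators*, Comm. Anal. Geom. **15** (2007), 569–587.
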